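\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\op}{\operatorname}
\newcommand{\Igu}{{\op{Igu}}}
\newcommand{\Vor}{{\op{Vor}}}
\newcommand{\Sat}{{\op{Sat}}}
\newcommand{\pure}{{\op{pure}}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Tr}{\op{Tr}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GL}{\op{GL}}
\newcommand{\SL}{\op{SL}}

\begin{document}

\title{Intersection rings of toroidal compactifications of $\calA_g$
for $g\le 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
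\maketitle

\begin{abstract}
We determine the intersection theory, in all codimensions, of the Igusa and
second Voronoi compactifications of $\calA_4$ and of every smooth projective
toroidal compactification of $\calA_g$ with $g\le5$. In the smooth case Hodge
and boundary classes generate the cohomology ring, and a finite recursion gives
all relations. For every $g\ge6$ these classes neither generate the cohomology
nor satisfy Poincar\'e duality.
\end{abstract}

\section{Introduction}

Let $\calA_g$ be the moduli stack of complex principally polarized abelian
$g$-folds, and let $X$ be the toroidal compactification given by a basic
projective admissible decomposition $\Sigma$. It is a smooth proper stack of
dimension $G_g=g(g+1)/2$. All cohomology has rational coefficients.
Intersection numbers are taken on the stack, so they are half of those on the
underlying variety.

There are two standard sources of classes on $X$. The Chern classes of the Hodge
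bundle generate the ring
$$
 R_g=\QQ[\lambda_1,\dots,\lambda_g]\big/
 \big((1+\lambda_1+\dots+\lambda_g)(1-\lambda_1+\dots\pm\lambda_g)-1\big),
$$
where the relation is imposed in each degree. Its top degree is $G_g$. This
degree is spanned by the top power of $L=\lambda_1$, and the integral
$\langle\ \rangle_g$ on it is fixed by
$$
 \langle\lambda_1\cdots\lambda_g\rangle_g=\prod_{j=1}^g\frac{|B_{2j}|}{4j}
$$
(cf.\ \cite{vdG2}). For $\alpha\in R_g$ and $k\le g$ we write
$\langle\alpha\rangle_k$ for the integral of its image in
$R_k=R_g/(\lambda_{k+1},\dots,\lambda_g)$. The second source is the ring
$P(\Sigma)$ of invariant piecewise polynomial functions on $\Sigma$. It
represents the boundary strata, decorated with Chern classes of their normal
directions. We put
$$
 T^*(X)=\op{im}\big(R_g\otimes P(\Sigma)\to H^*(X)\big).
$$

We shall prove that for $g\le5$
\begin{equation}\label{main}
 H^*(X)=\big(R_g\otimes P(\Sigma)\big)\Big/
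 \Big\{u:\ \int_Xuv=0\ \text{ for all }v\Big\}
\end{equation}
(Theorem \ref{low}), and that the integral is computed from $\Sigma$ by a finite
recursion with rational coefficients (Theorem \ref{numbers}). This determines
the ring of all cycles on $X$ modulo numerical equivalence. It applies to the
second Voronoi compactification $\calA_4^\Vor$, and it also yields the
cohomology ring of the singular Igusa compactification $\calA_4^\Igu$ (Theorem
\ref{four}). The range $g\le5$ is exact. For every $g\ge6$ and every $\Sigma$
the intersection pairing on $T^*(X)$ is degenerate, and hence
$T^*(X)\ne H^*(X)$ (Theorem \ref{high}).

We do not treat rational equivalence, and we give the multiplication by an
algorithm rather than by a table. Theorems \ref{low} and \ref{four} use Arthur's
classification \cite{Ar}, whose dependence on the weighted fundamental lemma is
explained in the introduction of \cite{CPT}. Theorems \ref{numbers} and
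\ref{high} do not use it.

For $g\le3$ the Chow ring of the standard compactification is known from the
work of Mumford and van der Geer (see \cite{vdG1}). Erdenberger, Grushevsky and
Hulek found the top intersection numbers of divisors on $\calA_4^\Igu$ and
$\calA_4^\Vor$ in \cite{EGH1}, and in \cite{EGH2} those numbers in any genus
which involve only torus rank at most two. Hulek and Tommasi \cite{HT} computed
the cohomology groups of $\calA_4^\Vor$ outside the middle degree and showed
that they are algebraic. Canning, Petersen and Ta\"ibi \cite{CPT} proved that
$H^*(X)$ is of Tate type exactly for $g\le6$. Bae, Feusi, Iribar L\'opez and
Molcho \cite{BFIM} determined the tautological rings in torus rank at most one,
and asked for generators and relations on deeper compactifications.

Several of our tools come from earlier work. The use of strata and weights
follows \cite{HT}, \cite{GHT} and \cite{CPT}. The dilation in Section 3 is a
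local Hecke operator as in \cite{Lo}, and it plays the part that multiplication
by an integer plays in \cite{BFIM}. Petersen and Tommasi \cite{PT} discovered,
for pointed curves of genus two, that cusp forms can destroy Poincar\'e duality
in a tautological ring. The cycle with which we detect this is
$\calA_1\times\calA_{g-1}$. Canning, Oprea and Pandharipande \cite{COP} showed
that it is not tautological in the Chow ring of $\calA_6$.

\section{The boundary strata}

We begin by fixing notation. Let $\Lambda=\ZZ^{2g}$ and $\Gamma=\Sp(\Lambda)$.
For a primitive isotropic sublattice $W\subset\Lambda$ of rank $r$ let
$\Omega_W\subset\Sym^2W_\RR$ be the positive definite cone. We view $\Sigma$ as
a $\Gamma$-invariant decomposition of $\calC=\bigcup_W\Omega_W$. Thus
$P(\Sigma)$ consists of the $\Gamma$-invariant functions on $\calC$ which are
rational polynomials on each cone. The relative interior of a cone $\sigma$ lies
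in a single $\Omega_W$, and we then say that $\sigma$ has support $W$ and rank
$r$.

Put $k=g-r$ and choose a symplectic splitting
$\Lambda=W\oplus\Lambda'\oplus W^*$. The pointwise stabilizer of $W$ is
$\Gamma_W=\Sp(\Lambda')\ltimes U(\ZZ)$, where $U$ is unipotent with Lie algebra
$$
 \mathfrak u=(W\otimes\Lambda')_\RR\oplus\Sym^2W_\RR .
$$

We identify a ray $\rho$ with its primitive generator. Let $x_\rho$ be the
piecewise linear function which is $1$ at $\rho$ and $0$ on all other rays, and
let $x_\sigma=\prod_{\rho\subset\sigma}x_\rho$. A \emph{monomial of type
$\sigma$} is a product $\mu=\prod_{\rho\subset\sigma}x_\rho^{a_\rho}$ with all
$a_\rho\ge1$. If $\sigma$ has support $W$ we put
$$
 \Tr\mu=\sum_{\gamma\in\Gamma/\Gamma_W}\mu\circ\gamma^{-1},
$$
and we use the same notation for other $\Gamma_W$-invariant functions. The sum
is finite on each cone. Taking one monomial from each $\Gamma$-orbit gives a
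basis of $P(\Sigma)$, finite in each degree. The basis elements of rank $>s$
span the functions which vanish at all points of rank $\le s$.

Let $p:X\to\calA_g^\Sat$ be the map to the Satake compactification. Let
$\calX_k$ be the universal abelian variety and $\Theta$ the symmetric theta
class, trivial along the zero section. Each $\ell\in W^*$ gives a map from
$\calX_k^r=\calX_k\otimes W$ to $\calX_k$. For linear forms $m$ on
$\Sym^2W_\QQ$ we define $\theta(m)\in H^2(\calX_k^r)$ by linearity and
$\theta(\ell^2)=2\ell^*\Theta$. We use the following standard facts (cf.\
\cite[Chapter IV]{FC}, \cite{Mu}, and \cite{Br}, \cite{MPS} for piecewise
polynomials). Here $\sigma$ has support $W$.

\begin{enumerate}
\item[(F1)] The stratum $Z_\sigma$ is the quotient of a torus bundle
$\calT_\sigma\to\calX_k^r$ by the finite stabilizer $G_\sigma$ of $\sigma$ in
$\GL(W)$.

\item[(F2)] The stack $\calT_\sigma$ is open in a smooth proper stack
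$\overline\calT_\sigma$, a $G_\sigma$-cover of the normalization of the closure
of $Z_\sigma$. Let $j_\sigma:\overline\calT_\sigma\to X$ be the natural map. If
$h$ is a polynomial in the $x_\rho$ with $\rho\subset\Sym^2W_\RR$, then
$\Tr(x_\sigma h)$ has class $j_{\sigma*}h$. On $\overline\calT_\sigma$ the
symbol $x_\rho$ means the class of the boundary branch belonging to $\rho$.

\item[(F3)] The part of $\overline\calT_\sigma$ over
$\calA_k\subset\calA_g^\Sat$ is a bundle of smooth complete toric varieties over
$\calX_k^r$, with fan given by the star of $\sigma$ in $\Sym^2W_\RR$. On this
part
\begin{equation}\label{linear}
 \sum_\rho m(\rho)\,x_\rho=-\theta(m).
\end{equation}

\item[(F4)] On $\overline\calT_\sigma$ the Hodge bundle has a trivial quotient
of rank $r$. Over $\calA_k$ the kernel is the Hodge bundle of $\calA_k$. In
particular $R_g\to H^*(\overline\calT_\sigma)$ factors through $R_k$.

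\item[(F5)] Hodge classes and piecewise polynomial classes are defined for every
arithmetic subgroup of $\Sp(2g,\QQ)$. They are compatible with refinement, with
passage to subgroups of finite index, and with conjugation in $\Sp(2g,\QQ)$.
\end{enumerate}

Fix $b=[B]\in\calA_k$ and let $Y_\sigma\to B^r$ be the fibre of
$\overline\calT_\sigma$ over $b$. The class $L$ comes from an ample class on
$\calA_k^\Sat$, whose top power is represented by points of $\calA_k$. Hence
(F2) gives
\begin{equation}\label{fibre}
 L^{G_k}\cdot\Tr(x_\sigma h)=\langle L^{G_k}\rangle_k\;
 j_{\sigma*}\big(h\cap[Y_\sigma]\big).
\end{equation}

\section{The intersection numbers}

In this section $g$ is arbitrary. Let
$$
 N_s=G_g-G_{g-s}=s(g-s)+\tfrac12s(s+1).
$$
For a splitting $\Lambda=W\oplus\Lambda'\oplus W^*$ let
$\delta\in\Sp(2g,\QQ)$ act by $2$, $1$, $\frac12$ on the three summands. A basis
of $W$ identifies $\Sym^2W_\RR$ with symmetric matrices $Q$. Let $\partial$ be
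the symmetric matrix with entries $\partial/\partial Q_{ii}$ on the diagonal and
$\frac12\partial/\partial Q_{ij}$ off it.

\begin{theorem}\label{numbers}
Let $f\in P(\Sigma)$ have degree $N>0$ and let $\alpha\in R_g$ have degree
$G_g-N$. If $N$ is none of $N_1,\dots,N_g$, then $\int_X\alpha f=0$. If $N=N_r$
and $k=g-r$, then
$$
 \int_X\alpha f=\langle\alpha\rangle_k\,I(f).
$$
Here $I$ is linear and is unchanged by refinement of $\Sigma$. For a monomial
$\mu$ of degree $N$ and type $\sigma$, with support $W$ of rank $s$, it is given
by the following rules.
\begin{enumerate}
\item[\rm(a)] If $s>r$, then $I(\Tr\mu)=0$.
\item[\rm(b)] If $s=r$, then
$$
 I(\Tr\mu)=\det(-2\partial)^k\sum_{\kappa}\frac{\mu|_\kappa}{x_\kappa|_\kappa},
$$
where $\kappa$ runs over the finitely many maximal cones in $\Sym^2W_\RR$
containing $\sigma$, and the restrictions are read as polynomials in $Q$.
\item[\rm(c)] If $s<r$, then $\Tr(4^N\mu-\mu\circ\delta)$ is a combination of
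traces of monomials of rank $>s$ on a basic projective refinement of $\Sigma$,
and
$$
 I(\Tr\mu)=\frac{I\big(\Tr(4^N\mu-\mu\circ\delta)\big)}{4^N-4^{N_s}} .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
We may take $f=\Tr\mu$, and we compare $N$ with $N_s$. If $N<N_s$, then
$\deg\alpha>G_{g-s}$, so $\alpha f=0$ by (F2) and (F4).

Let $N=N_s$, so that $s=r$. In $R_k$ the class $\alpha$ is a multiple of
$L^{G_k}$. Writing $\mu=x_\sigma h$, we get from (\ref{fibre})
$$
 \int_X\alpha f=\langle\alpha\rangle_k\int_{Y_\sigma}h .
$$
By toric localization \cite{Br}, the equivariant integral of $h$ over a fibre of
$Y_\sigma\to B^r$ is the sum $q$ appearing in (b). It is a homogeneous
polynomial of degree $rk$ in $Q$. By (\ref{linear}) the pushforward of $h$ to
$B^r$ is obtained from $q$ by substituting $-\theta(m)$ for each linear form
$m$. Write $m(Q)=\op{tr}(mQ)$ with $m$ symmetric. Riemann--Roch on $B^r$ gives
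$$
 \int_{B^r}(-\theta(m))^{rk}=(rk)!\,\det(-2m)^k=\det(-2\partial)^k\,m(Q)^{rk}.
$$
Powers of linear forms span the polynomials of degree $rk$. Therefore
$\int_{Y_\sigma}h=\det(-2\partial)^kq$.

Finally let $N>N_s$. We claim that
\begin{equation}\label{dilate}
 \int\alpha\,\Tr(\mu\circ\delta)=4^{N_s}\int\alpha\,\Tr\mu .
\end{equation}
Let $\Gamma_1\subset\Gamma_2$ be arithmetic groups and let $f_1$ be a
$\Gamma_1$-invariant piecewise polynomial. Let $f_2$ be the sum of its
translates over $\Gamma_2/\Gamma_1$. Then the integral of $\alpha f_1$ at level
$\Gamma_1$ equals that of $\alpha f_2$ at level $\Gamma_2$. Indeed, by (F5) we
may pull both back to a normal subgroup of finite index in $\Gamma_2$ contained
in $\Gamma_1$, and there all translates of $\alpha f_1$ have the same integral.

Conjugation by $\delta$ centralizes $\Sp(\Lambda')$ and multiplies the two
summands of $\mathfrak u$ by $2$ and $4$. So it maps $\Gamma_W$ onto a subgroup
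of itself, of index
$$
 2^{2s(g-s)}\,4^{s(s+1)/2}=4^{N_s}.
$$
In particular $\Gamma_W$ lies in $\Gamma_1=\Gamma\cap\delta^{-1}\Gamma\delta$.
Let $f_1$ be the sum of the translates of $\mu\circ\delta$ over
$\Gamma_1/\Gamma_W$. It is piecewise polynomial on $\delta^{-1}\Sigma$. For
$\Gamma_2=\Gamma$ we get $f_2=\Tr(\mu\circ\delta)$. This is a finite sum of
translates of $f_1$, hence piecewise polynomial on a basic projective admissible
refinement of $\Sigma$. For $\Gamma_2=\delta^{-1}\Gamma\delta$ we get
$f_2=4^{N_s}(\Tr\mu)\circ\delta$. Comparing the two and using (F5) proves
(\ref{dilate}). It follows that
$$
 (4^N-4^{N_s})\int\alpha\,\Tr\mu=\int\alpha\,\Tr(4^N\mu-\mu\circ\delta).
$$

Both $\mu$ and $\mu\circ\delta$ vanish on $\Omega_{W'}$ unless $W'\supset W$. On
$\Omega_W$ the map $\delta$ is multiplication by $4$. Hence
$4^N\mu-\mu\circ\delta$ vanishes at all points of rank $\le s$, and its trace is
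a combination of basis elements of rank $>s$.

The theorem now follows by descending induction on $s$, for all $\Sigma$ at
once. Taking $\alpha=L^{G_k}$ shows that the outcome of the recursion does not
depend on the choices made.
\end{proof}

\begin{remark}
The first assertion contains the vanishing seen in \cite{EGH1} and conjectured
in \cite{EGH2}. For (\ref{main}) we need the values for all $\alpha$ and $f$,
since divisors do not generate $H^*(X)$ in general.
\end{remark}

\section{The compactifications in genus at most five}

For a smooth stack $Z$ let $H^*_\pure(Z)=\bigoplus_jW_jH^j(Z)$ be the lowest
weight part of its cohomology. Restriction to an open substack is surjective on
this part. Let $\VV_\nu$ be the local system on $\calA_k$ with highest weight
$\nu_1\ge\dots\ge\nu_k\ge0$, and let $\VV$ be the standard one.

\begin{theorem}\label{low}
For $g\le5$ we have $H^*(X)=T^*(X)$, and this ring is given by
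{\rm(\ref{main})} and Theorem \ref{numbers}. In particular all cohomology of $X$
is algebraic, and $H^*(X)$ is the rational Chow ring modulo numerical
equivalence.
\end{theorem}

\begin{proof}
We first recall two results on automorphic forms. By Arthur's classification, in
the form given in \cite[Section 2]{CPT}, the intersection cohomology
$IH^*(\calA_k^\Sat,\VV_\nu)$ is, after extension of scalars, a direct sum
indexed by formal sums $\bigoplus_i\pi_i[d_i]$. The $\pi_i$ are self-dual
algebraic cuspidal representations of level one of general linear groups. They
are subject to the following condition. As $i$ varies, $w$ runs through the
infinitesimal character of $\pi_i$, and $0\le j<d_i$, the numbers
$w+\frac{d_i-1}2-j$ run exactly once through
$$
 0,\ \pm(\nu_1+k),\ \dots,\ \pm(\nu_k+1).
$$
The summand indexed by $1[2k+1]$ is the cohomology of the compact dual, and it
maps to the Hodge classes $R_k$ in $H^*(\calA_k)$. Secondly, by
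\cite[Theorem F]{CL}, such a $\pi_i$ is the trivial representation of $\GL_1$ if
its motivic weight $2\max w$ is less than $11$.

Suppose that $\nu_1+k\le5$. Then every $\pi_i$ is trivial. Each $d_i$ is odd,
because the numbers above are integers. So each summand contributes the number
$0$, and there is only one summand. Thus $\nu=0$ and the index is $1[2k+1]$. Now
$IH^*(\calA_k^\Sat,\VV_\nu)$ surjects onto the lowest weight part of
$H^*(\calA_k,\VV_\nu)$ (cf.\ \cite{PS}). This part therefore vanishes for
$\nu\ne0$, and it is spanned by $R_k$ for $\nu=0$.

Next let $k+r=g\le5$. The Leray spectral sequence of $\calX_k^r\to\calA_k$
degenerates, and its coefficients are $(\bigwedge^*\VV)^{\otimes r}$. Each
constituent $\VV_\nu$ has $\nu_1\le r$, so only the trivial constituents
contribute to $H^*_\pure(\calX_k^r)$. By the first fundamental theorem for the
symplectic group, the invariants in $(\bigwedge^*\VV)^{\otimes r}$ are generated
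by those of degree two, which are the $\theta(m)$. Hence $H^*_\pure(\calX_k^r)$
is generated by $R_k$ and the $\theta(m)$.

Let $\sigma$ have rank $r$. As $\calT_\sigma$ is open in a vector bundle over
$\calX_k^r$, the same classes generate $H^*_\pure(\calT_\sigma)$. On
$\calT_\sigma$ the classes $x_\rho$ with $\rho\not\subset\sigma$ vanish. So
(\ref{linear}) and (F4) show that $R_g\otimes\QQ[x_\rho:\rho\subset\sigma]$
surjects onto $H^*_\pure(\calT_\sigma)$. Taking invariants gives a surjection
\begin{equation}\label{onto}
 R_g\otimes\QQ[x_\rho:\rho\subset\sigma]^{G_\sigma}\longrightarrow
 H^*_\pure(Z_\sigma).
\end{equation}

Let $X_d\subset X$ be the open union of the strata of codimension at most $d$.
By strictness of weights the Gysin sequence gives an exact sequence
$$
 \bigoplus_{\dim\sigma=d}H^{j-2d}_\pure(Z_\sigma)\longrightarrow
 H^j_\pure(X_d)\longrightarrow H^j_\pure(X_{d-1}),
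$$
with one term for each orbit of cones. By (\ref{onto}) and (F2), the image of
the first map is spanned by restrictions of classes $\alpha\Tr(x_\sigma h)$.
Induction on $d$ shows that $T^*(X)$ surjects onto every $H^*_\pure(X_d)$. Since
$H^*(X)$ is pure, we obtain $T^*(X)=H^*(X)$. The remaining assertions follow
from Poincar\'e duality.
\end{proof}

\begin{remark}
The perfect cone, central cone and second Voronoi compactifications of $\calA_5$
are singular. The theorem applies to any basic projective refinement of their
fans, and top intersection numbers of their cohomology classes can be computed
after pullback to it.
\end{remark}

\section{The Igusa and Voronoi compactifications of $\calA_4$}

We now turn to the two spaces studied in \cite{EGH1}. The second Voronoi
decomposition $\Sigma^\Vor$ is basic and projective for $g=4$. It arises from
the Igusa decomposition by star subdivision of the second perfect cone, and of
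its translates, at a ray $\eta$ (cf.\ \cite{HS}). The map
$\pi:\calA_4^\Vor\to\calA_4^\Igu$ contracts the corresponding divisor $E$ to a
point and is an isomorphism elsewhere. The twelve rays of the second perfect
cone are the squares of the minimal vectors of $D_4$. They form three orthogonal
frames, and the four rays of each frame have sum $\eta$.

\begin{theorem}\label{four}
The ring $H^*(\calA_4^\Vor)$ is given by {\rm(\ref{main})} with
$\Sigma=\Sigma^\Vor$. Restriction to $E$ is the surjection
$$
 \op{res}:H^*(\calA_4^\Vor)\longrightarrow
 \big(\QQ[h_1,h_2,h_3]/(h_1^4,h_2^4,h_3^4)\big)^{S_3}
$$
obtained by substituting $\lambda_j=0$, $x_\rho=h_i$ for $\rho$ in the $i$-th
frame, $x_\eta=-h_1-h_2-h_3$, and $x_\rho=0$ for all other rays. The map $\pi^*$
identifies $H^*(\calA_4^\Igu)$ with the subring $\op{res}^{-1}(\QQ)$.
\end{theorem}

\begin{proof}
The first assertion is a case of Theorem \ref{low}. The twelve rays span a space
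of dimension ten, so the equality of the three frame sums gives all relations
among them. The dual cone is thus the cone over a product of three tetrahedra.
As the subdivision is basic, the star of $\eta$ gives the fan of $(\PP^3)^3$. No
cone contains two translates of $\eta$. Hence $E$ is the quotient of $(\PP^3)^3$
by the stabilizer $W(F_4)$ of $\eta$, which induces all permutations of the
frames. This gives $H^*(E)$ and the restrictions of the $x_\rho$ for
$\rho\ne\eta$. The Hodge classes restrict to zero by (F4).

Now choose a linear form which is $1$ on one ray of each frame and $0$ on the
other nine. It is $1$ on $\eta$, so (\ref{linear}) reads
$x_\eta+h_1+h_2+h_3=0$. The sum of $x_\rho^j$ over all rays of rank one
restricts to $4(h_1^j+h_2^j+h_3^j)$. These power sums generate the invariants,
so $\op{res}$ is onto. The reduced cohomology of $\calA_4^\Igu$ is
$H^*(\calA_4^\Vor,E)$, and by the exact sequence of the pair this is the kernel
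of $\op{res}$.
\end{proof}

\begin{remark}
We find $E^{10}=-\frac1{1152}\int_{(\PP^3)^3}(h_1+h_2+h_3)^9=-\frac{35}{24}$,
the value given in \cite{EGH1}. This is the number on the stack, because
$W(F_4)$ contains $-1$. In the normalization used there for the numbers $a_k$ it
has to be doubled.
\end{remark}

\begin{remark}
We illustrate the recursion for $g=4$ and $N=7$. By rule (a), $I(f)$ depends only
on the restriction of $f$ to the cone
$\{xe_1^2+ye_2^2+z(e_1+e_2)^2: x,y,z\ge0\}$. This restriction is a symmetric
polynomial. On the monomial symmetric functions the values are
$$
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
m_7&m_{61}&m_{52}&m_{43}&m_{511}&m_{421}&m_{331}&m_{322}\\
\hline
\vphantom{\dfrac12}\frac{30}7&-12&20&-60&6&-12&6&2\\
\hline
\end{array}
$$
The last seven come from rule (b), with
$$
 \det(2\partial)=2(\partial_x\partial_y+\partial_y\partial_z+\partial_z\partial_x)
 -\partial_x^2-\partial_y^2-\partial_z^2 .
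$$
One use of rule (c) gives
$I(m_7)=\frac4{63}\det(2\partial)^2H_4(x,x+\frac y2,x+\frac z2)$, where $H_4$ is
the complete symmetric polynomial of degree four. The table gives
$I((x+y+z)^7)=-\frac{10554}7$. Multiplying by
$\langle L^3\rangle_2=\frac1{2880}$ we get $-\frac{1759}{3360}$. This is half of
the number $a_3$, which \cite{EGH1} obtained from intersection numbers on
$\overline{\mathcal M}_4$.
\end{remark}

\section{The compactifications in genus at least six}

It remains to show that Theorem \ref{low} holds in no higher genus.

\begin{theorem}\label{high}
For every $g\ge6$ there is a nonzero class $t\in T^*(X)$ with $\int_Xtu=0$ for
all $u\in T^*(X)$. In particular $T^*(X)\ne H^*(X)$. For $g\ne7$ one can take
for $t$ the class of a cycle of dimension $g-1$.
\end{theorem}

\begin{proof}
We identify the homology and the cohomology of $X$ by Poincar\'e duality.

\medskip\noindent
\emph{Step 1. Let $b=[B]\in\calA_k\subset\calA_g^\Sat$. Every topological cycle
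in $X$ lying over a sufficiently small neighbourhood of $b$ has its class in
$T^*(X)$.}

The map $p$ is proper and $p^{-1}(b)$ is a deformation retract of a
neighbourhood. So such a class comes from $H_*(p^{-1}(b))$. This fibre is
covered by the images of finitely many smooth proper varieties $Y_\sigma$, with
$\sigma$ of rank $r=g-k$. By \cite[Proposition 8.2.7]{De}, the images of the
$H_*(Y_\sigma)$ in $H_*(X)$ span that of $H_*(p^{-1}(b))$.

By Leray--Hirsch, $H^*(Y_\sigma)$ is a quotient of
$H^*(B^r)\otimes\QQ[x_\rho]$. The monodromy group $\Sp(2k,\ZZ)$ acts
semisimply on the first factor and trivially on the second. Pushforward to $X$
is invariant under monodromy, since it factors through the homology of the whole
family over $\calA_k$. Its image is therefore the image of the invariants. These
are polynomials in the $\theta(m)$ and the $x_\rho$, and by (\ref{linear}) they
are polynomials in the $x_\rho$ alone. Formula (\ref{fibre}) shows that their
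pushforwards lie in $T^*(X)$.

\medskip\noindent
\emph{Step 2. A test space near the boundary of rank two.}

Assume $g\ne7$ until Step 5. Take $W=\ZZ e_1\oplus\ZZ e_2$ and $k=g-2$, and let
$B$ be very general, with period matrix $\tau_0$. The map
$(u,Q)\mapsto u\cdot\op{diag}(iQ,\tau_0)$ identifies $U(\RR)\times\Omega_W$ with
the set of points of the Siegel space $\mathbb H_g$ whose lower right block is
$\tau_0$. The group $\Gamma_b=\SL(2,\ZZ)\ltimes U(\ZZ)$ acts on this set.

The surface $\det Q=c$ in $\Omega_W$ is a copy of the upper half plane. Let
$\mathcal Y$ be the usual $\SL(2,\ZZ)$-invariant tree in it, dual to the Farey
tessellation, and put
$$
 M=\Gamma_b\backslash\big(U(\RR)\times\mathcal Y\big).
$$
This space is compact and maps to $\calA_g$. As $c\to\infty$ its image tends to
$b$ in $\calA_g^\Sat$. We fix a large $c$. By Step 1 the image of $H_*(M)$ in
$H_*(X)$ lies in $T^*(X)$.

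Every class of positive degree in $T^*(X)$ pulls back to zero on $M$. For the
boundary classes this is clear. The Hodge bundle is flat on $M$, because the
elements of $\Gamma_b$ have lower left block zero and so have constant factor of
automorphy.

Let $\xi\in H^{2g-2}(X)$ be the class of the closure of the locus
$\calA_1\times\calA_{g-1}$. It suffices to show that $\xi|_M\ne0$. Then we can
take for $t$ the image of any class in $H_{2g-2}(M)$ on which $\xi$ is nonzero.

\medskip\noindent
\emph{Step 3. The product locus in $M$.}

Since $B$ is simple, $(\infty,b)$ is the only point of the compact space
$\calA_1^\Sat\times\calA_{g-1}^\Sat$ which maps to $b$. So every product close
to $b$ is represented by a point of $\mathbb H_1\times\mathbb H_{g-1}$ close to
$\tau_0$ in the Satake topology. Points close to $\tau_0$ are
$\Gamma$-equivalent only through the stabilizer of $\tau_0$. This stabilizer is
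generated by $\Gamma_b$ and by sign changes which preserve
$\mathbb H_1\times\mathbb H_{g-1}$. Hence, for large $c$, the only branches of
the product locus which meet $U(\RR)\times\mathcal Y$ are
$\Gamma_b$-translates of $\mathbb H_1\times\mathbb H_{g-1}$.

The branch $\mathbb H_1\times\mathbb H_{g-1}$ meets $U(\RR)\times\Omega_W$
transversally in $U'(\RR)\times\{Q_{12}=0\}$, where $U'$ has Lie algebra
$$
 \mathfrak u'=(e_2\otimes\Lambda'_\RR)\oplus\RR e_1^2\oplus\RR e_2^2 .
$$
The geodesic $Q_{12}=0$ meets $\mathcal Y$ once, transversally, in the midpoint
of an edge. Let $s_2=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$,
which reverses this edge. Let $s_3$ be an element of order three fixing one of
its vertices.

Put $V=H^{2k+1}(U(\ZZ)\backslash U(\RR),\RR)$, and let $w\in V$ be dual to the
submanifold $U'(\ZZ)\backslash U'(\RR)$. Over the midpoint the product locus
consists of this submanifold and its image under $s_2$. Consider the exact
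sequence for $M$ and the complement of the fibre over the midpoint. This
complement retracts to the fibre over a vertex, so the sequence reads
$$
 V^{\langle-1,s_3\rangle}\xrightarrow{\ 1-s_2\ }\{v\in V:s_2v=-v\}
 \longrightarrow H^{2k+2}(M,\RR).
$$
The element $s_2$ preserves the complex orientations of the normal spaces to the
branches, but reverses the edge. So $\xi|_M$ is a nonzero multiple of the image
of $(1-s_2)w$. Therefore $\xi|_M\ne0$ as soon as there is a linear map
$\Phi:V\to\CC$ with
\begin{equation}\label{period}
 \Phi\circ(1+s_2)=0,\qquad\Phi\circ(1+s_3+s_3^2)=0,\qquad\Phi(w)\ne0 .
\end{equation}
Indeed, an equation $(1-s_2)w=(1-s_2)v$ with $s_3v=v$ would give
$2\Phi(w)=2\Phi(v)=0$.

\medskip\noindent
\emph{Step 4. Construction of $\Phi$.}

By Nomizu's theorem \cite{No} we have $V=H^{2k+1}(\mathfrak u)$, which is a
representation of $\SL(2,\RR)$. For $\ell\in W_\RR^*$ let
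$\omega_\ell\in\mathfrak u^*$ be $\ell^2$ on $\Sym^2W_\RR$ and zero on the other
summand. Up to a nonzero constant, $\vartheta_\ell=d\omega_\ell$ is the pullback
under $\ell\otimes1$ of the symplectic form on $\Lambda'_\RR$. Thus
$\vartheta_\ell^{k+1}=0$ and $\omega_\ell\vartheta_\ell^k$ is closed. With
$n=2k+2=2g-2$ we obtain an equivariant linear map
$$
 \iota:\Sym^nW_\RR^*\to V,\qquad\ell^n\mapsto[\omega_\ell\vartheta_\ell^k].
$$
Let $\ell_1,\ell_2$ be dual to $e_1,e_2$. The class $\iota(\ell_1^n)$ restricts
to the volume class of the Heisenberg algebra
$(e_1\otimes\Lambda'_\RR)\oplus\RR e_1^2$, so $\iota\ne0$. The source is
irreducible and $V$ is semisimple. Hence $\iota$ embeds $\Sym^nW^*_\RR$ as a
direct summand.

For $\ell=a_1\ell_1+a_2\ell_2$ write
$\omega_\ell=a_1^2\omega_{11}+2a_1a_2\omega_{12}+a_2^2\omega_{22}$, and put
$\vartheta_{ij}=d\omega_{ij}$. The form $\omega_{12}\vartheta_{11}^k$ spans the
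top exterior power of the annihilator of $\mathfrak u'$, so $w$ is a nonzero
multiple of its class. Comparing coefficients of $a_1^{n-1}a_2$ gives
$$
 n\,\iota(\ell_1^{n-1}\ell_2)
 =[2\omega_{12}\vartheta_{11}^k+2k\,\omega_{11}\vartheta_{12}\vartheta_{11}^{k-1}]
 =n\,[\omega_{12}\vartheta_{11}^k].
$$
The last equality holds because
$$
 d(\omega_{11}\omega_{12}\vartheta_{11}^{k-1})
 =\omega_{12}\vartheta_{11}^k-\omega_{11}\vartheta_{12}\vartheta_{11}^{k-1}.
$$
Hence $w$ is a nonzero multiple of $\iota(\ell_1^{n-1}\ell_2)$.

As $g=6$ or $g\ge8$, there is a cuspidal Hecke eigenform $\phi$ of weight
$2g=n+2$ for $\SL(2,\ZZ)$. For $q\in\Sym^nW_\RR^*$ we put
$$
 \Phi(\iota(q))=\int_0^{i\infty}\phi(\tau)\,q(\tau e_1+e_2)\,d\tau,
$$
and we let $\Phi$ vanish on an invariant complement. The first two conditions in
(\ref{period}) are the usual period relations. They hold because $s_2$ reverses
the path, while its three translates under $s_3$ bound an ideal triangle.
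Finally $\Phi(w)$ is a nonzero multiple of the $L$-value $L(\phi,2g-2)$. Since
$2g-2>g+1$, the Euler product converges absolutely at this point, and the value
is nonzero. This proves the theorem for $g\ne7$.

\medskip\noindent
\emph{Step 5. The case $g=7$.}

The case $g=6$ gives a class $z\in H_{10}(\calA_6)$ which can be represented
arbitrarily close to a point $b\in\calA_4$. All Hodge classes vanish on $z$, and
the class $\xi$ of $\calA_1\times\calA_5$ does not. Let
$\varpi:\calX_6\to\calA_6$ be the universal family, and let $j:\calX_6\to X$ be
the map onto the stratum of rank one. Put $t=j_*\varpi^!z$, where $\varpi^!$
takes the full preimage of a cycle. By Step 1, $t$ lies in $T^*(X)$.

By (F4) and (\ref{linear}), $j^*T^*(X)$ is spanned by the classes
$\varpi^*\alpha\cdot\Theta^i$ with $\alpha\in R_6$. We have
$\varpi_*\Theta^6=6!$ and $\varpi_*\Theta^i=0$ for $i\ne6$. So all these classes
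vanish on $\varpi^!z$, and $t$ is orthogonal to $T^*(X)$.

Let $D$ and $Z$ be the closures in $X$ of $j(\calX_6)$ and of
$j(\varpi^{-1}(\calA_1\times\calA_5))$. The normal bundle of $j$ has class
$-2\Theta$. Hence $j^*([Z]\cdot D^5)$ is a nonzero multiple of
$\varpi^*\xi\cdot\Theta^6$. This class does not vanish on $\varpi^!z$, and so
$t\ne0$.
\end{proof}

\begin{remark}
Every element of $T^*(X)$ lifts to the subring of the Chow ring generated by
Hodge and boundary classes. The intersection pairing on that subring is
therefore also degenerate for all $g\ge6$.
\end{remark}

\begin{thebibliography}{EGH2}

\bibitem[Ar]{Ar} J.~Arthur, The endoscopic classification of representations:
orthogonal and symplectic groups. AMS Colloquium Publications {\bf 61}, 2013.

\bibitem[BFIM]{BFIM} Y.~Bae, J.~Feusi, A.~Iribar L\'opez, S.~Molcho, Weight
decomposition for toroidal abelian fibrations. Preprint arXiv:2608.14337.

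\bibitem[Br]{Br} M.~Brion, Piecewise polynomial functions, convex polytopes and
enumerative geometry. Banach Center Publ. {\bf 36} (1996), 25--44.

\bibitem[COP]{COP} S.~Canning, D.~Oprea, R.~Pandharipande, Tautological and
non-tautological cycles on the moduli space of abelian varieties.
arXiv:2408.08718.

\bibitem[CPT]{CPT} S.~Canning, D.~Petersen, O.~Ta\"ibi, The low degree
cohomology of compactifications of $A_g$. Preprint arXiv:2601.05888.

\bibitem[CL]{CL} G.~Chenevier, J.~Lannes, Automorphic forms and even unimodular
lattices. Springer, 2019.

\bibitem[De]{De} P.~Deligne, Th\'eorie de Hodge III. Publ. Math. IH\'ES
{\bf 44} (1974), 5--77.

\bibitem[EGH1]{EGH1} C.~Erdenberger, S.~Grushevsky, K.~Hulek, Intersection
theory of toroidal compactifications of $\calA_4$. arXiv:math/0503017.

\bibitem[EGH2]{EGH2} C.~Erdenberger, S.~Grushevsky, K.~Hulek, Some intersection
numbers of divisors on toroidal compactifications of $\calA_g$. J. Algebraic
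Geom. {\bf 19} (2010), 133--171.

\bibitem[FC]{FC} G.~Faltings, C.-L.~Chai, Degeneration of abelian varieties.
Springer, 1990.

\bibitem[vdG1]{vdG1} G.~van der Geer, The Chow ring of the moduli space of
abelian threefolds. J. Algebraic Geom. {\bf 7} (1998), 753--770.

\bibitem[vdG2]{vdG2} G.~van der Geer, Cycles on the moduli space of abelian
varieties. In: Moduli of curves and abelian varieties, Vieweg, 1999, 65--89.

\bibitem[GHT]{GHT} S.~Grushevsky, K.~Hulek, O.~Tommasi, Stable cohomology of the
perfect cone toroidal compactification of $\calA_g$. J. Reine Angew. Math.
{\bf 741} (2018), 211--254.

\bibitem[HS]{HS} K.~Hulek, G.~K.~Sankaran, The nef cone of toroidal
compactifications of $\calA_4$. Proc. London Math. Soc. {\bf 88} (2004),
659--704.

\bibitem[HT]{HT} K.~Hulek, O.~Tommasi, Cohomology of the second Voronoi
compactification of $\calA_4$. Doc. Math. {\bf 17} (2012), 195--244.

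\bibitem[Lo]{Lo} E.~Looijenga, $L^2$-cohomology of locally symmetric varieties.
Compositio Math. {\bf 67} (1988), 3--20.

\bibitem[MPS]{MPS} S.~Molcho, R.~Pandharipande, J.~Schmitt, The Hodge bundle,
the universal $0$-section, and the log Chow ring of the moduli space of curves.
Compositio Math. {\bf 159} (2023), 306--354.

\bibitem[Mu]{Mu} D.~Mumford, Hirzebruch's proportionality theorem in the
non-compact case. Invent. Math. {\bf 42} (1977), 239--272.

\bibitem[No]{No} K.~Nomizu, On the cohomology of compact homogeneous spaces of
nilpotent Lie groups. Ann. of Math. {\bf 59} (1954), 531--538.

\bibitem[PS]{PS} C.~Peters, M.~Saito, Lowest weights in cohomology of variations
of Hodge structure. Nagoya Math. J. {\bf 206} (2012), 1--24.

\bibitem[PT]{PT} D.~Petersen, O.~Tommasi, The Gorenstein conjecture fails for
the tautological ring of $\overline{\mathcal M}_{2,n}$. Invent. Math. {\bf 196}
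(2014), 139--161.

\end{thebibliography}

\end{document}
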